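\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{notations}{Notations}
\newtheorem*{remarque}{Remark}

\def\F{\mathbb{F}}
\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\A{\mathcal{A}}
\def\U{\mathcal{U}}
\def\T{\mathcal{T}}
\def\N{\mathsf{N}}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title[Carlitz logarithms and the sum of the heights]{Linear forms in Carlitz logarithms:\\ from the product of the heights to their sum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Baker's method bounds a nonzero linear form in logarithms from below in terms of the product of the heights involved. Conjectures of Lang--Waldschmidt and of Baker predict that the sum should suffice. We prove estimates of this kind over function fields. If $\lambda_1,\dots,\lambda_n$ are Carlitz logarithms of points of total height $H$, and $P$ is a polynomial of bounded degree that does not vanish at them, then $\log|P(\lambda_1,\dots,\lambda_n)|\geq -C(h(P)+H\log H)$, with $C$ independent of the points. This is optimal up to the factor $\log H$, and it extends to all Anderson $t$-modules and all places. For linear forms with integral coefficients on a Drinfeld module we also obtain a sharp estimate at any finite set of places, with a constant independent of the number of logarithms.
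\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a finite field $\F_q$ of characteristic $p$ and put $k=\F_q(\theta)$. Let $\C_\infty$ be the completed algebraic closure of $\F_q(\!(1/\theta)\!)$, with $|\theta|=q$. Real logarithms are taken in base $q$. The Carlitz exponential
$$\exp_C(z)=\sum_{j\geq0}\frac{z^{q^j}}{D_j},\qquad D_j=\prod_{i=0}^{j-1}(\theta^{q^j}-\theta^{q^i}),$$
maps $\C_\infty$ onto itself, and we call $\lambda$ a Carlitz logarithm of $\exp_C(\lambda)$. The algebraic relations between logarithms of algebraic points are known.

\begin{thm}[Papanikolas \cite{Pap}]\label{papanikolas}
Carlitz logarithms of elements of $\overline k$ that are linearly independent over $k$ are algebraically independent over $\overline k$.
\end{thm}

The original proof rests on the criterion of Anderson, Brownawell and Papanikolas \cite{ABP}. G.~Estienne \cite{Est}, extending work of L.~Denis \cite{Den06}, has recently found a proof by Mahler's method. Linear relations between logarithms on $t$-modules are described by a theorem of J.~Yu \cite{Yu}, and there are qualitative results at finite places in \cite{ChenV,Mat}.

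Diophantine applications need more than the non-vanishing of $P(\lambda_1,\dots,\lambda_n)$. They need a lower bound, and their strength depends on how this bound varies with the points. Consider the classical form $\Lambda=b_1\log a_1+\dots+b_n\log a_n\neq0$, with integers $a_i\geq2$ and $|b_i|\leq B$, where $B\geq2$. There are three estimates to compare:
\begin{itemize}
\item Baker's method proves $\log|\Lambda|\geq-C(n)\log B\prod_i\log a_i$, see \cite{BW};
\item Baker's refinement of the $abc$ conjecture predicts $\log|\Lambda|\geq-C\log B\sum_i\log a_i$, together with a version that involves all places at once \cite{Bak};
\item the Lang--Waldschmidt conjecture (\cite{Lang}, \cite[Conjecture 2.5]{Wal}) predicts $\log|\Lambda|\geq-C(n)(\log B+\sum_i\log a_i)$.
\end{itemize}
As far as we know, the last two are open. For Drinfeld modules, the reference result is that of V.~Bosser \cite{Bos}. It concerns linear forms at an infinite place and has the multiplicative shape of the first estimate. For fixed points it gives $-C\log B\log\log B$, see \cite[Fact 3.1]{GT}. In this article we prove an analogue of the second estimate, and an analogue of the third up to one logarithmic factor.

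Let $K$ be a finite extension of $k$. For a place $w$ of $K$, let $\deg w$ be the degree of its residue field over $\F_q$, and put $|x|_w=q^{-\ord_w(x)\deg w}$. Let $F$ be a finite family of elements of $K$, or of polynomials or matrices over $K$. We write $\|F\|_w$ for the largest absolute value of a coefficient, and
$$h_w(F)=\log\max(1,\|F\|_w),\qquad h(F)=\sum_wh_w(F).$$
In particular $h(\alpha_1,\dots,\alpha_n)\leq h(\alpha_1)+\dots+h(\alpha_n)$.

\begin{thm}\label{carlitz}
Let $K\subset\C_\infty$ be a finite extension of $k$, and let $n,d\geq1$. There is an effective constant $C=C(K,n,d)$ with the following property. Let $\lambda_1,\dots,\lambda_n$ be Carlitz logarithms of $\alpha_1,\dots,\alpha_n\in K$, and put
$$H=\max\{q,\ h(\alpha_1)+\dots+h(\alpha_n),\ |\lambda_1|,\dots,|\lambda_n|\}.$$
If $P\in K[X_1,\dots,X_n]$ has degree at most $d$ and $P(\lambda_1,\dots,\lambda_n)\neq0$, then
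$$\log|P(\lambda_1,\dots,\lambda_n)|\geq-C\big(h(P)+H\log H\big).$$
\end{thm}

The terms $|\lambda_i|$ in $H$ account, as usual, for the choice of branch. By Theorem \ref{papanikolas}, the bound applies to every $P\neq0$ when the $\lambda_i$ are linearly independent over $k$. The coefficient of $h(P)$ does not depend on the points. For instance, the irrationality exponents of all nonzero Carlitz logarithms of elements of $k$ are bounded in terms of $q$ alone.

The bound cannot be better than linear in $H$, as one sees with $\alpha=\theta^{-H}$ and $P=X$. It cannot be better than linear in $h(P)$, as one sees with $P=X-\beta$, where $\beta$ is a truncated expansion of $\lambda$. We do not know whether the factor $\log H$ can be removed. Our constants are large, and we make no claim about the precise exponents in the Lang--Waldschmidt conjecture.

Theorem \ref{carlitz} is a case of a statement that is also uniform in the field, the place and the module. A $t$-module of dimension $n$ over $K$ \cite{And} is an $\F_q$-algebra homomorphism $a\mapsto\phi_a$ from $\F_q[t]$ to $\Mat_n(K)[\tau]$, where $\tau$ is the $q$-th power map, such that
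\begin{equation}\label{tmodule}
\phi_t=A_0+A_1\tau+\dots+A_r\tau^r,\qquad (A_0-\theta)^n=0.
\end{equation}
We assume that $r\geq1$ and $A_r\neq0$. Drinfeld modules are the case of dimension one. The \emph{depth} of a logarithm (Definition \ref{depth}) measures how far the point must be divided or multiplied to reach an explicit ball on which the logarithm series converges. For a fixed module and an infinite place, the depth of $\lambda$ is at most $\log\max(1,|\lambda|_w)+O(1)$.

Let $\iota$ be the inseparable degree of $K/k$. Then $K$ is a separable extension of $\F_q(\theta^{1/\iota})$, and we let $\Delta_K$ be the degree of the different of this extension.

\begin{thm}\label{main}
Let $\phi$ be as in \eqref{tmodule}, let $w$ be any place of $K$, and let $\lambda$ be a $w$-adic logarithm of depth at most $s$ of a point $\alpha\in K^n$. Put
$$H=\max\{q,\ h(\theta,A_0,\dots,A_r,\alpha)+\Delta_K+\deg w\}.$$
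If $P\in K[X_1,\dots,X_n]$ has degree at most $d$, where $d\geq1$, and $P(\lambda)\neq0$, then
$$\log|P(\lambda)|_w\geq-C\big(h(P)+H(s+\log H)\big),$$
where $C$ is effective and depends only on $q,n,r,d,\iota$.
\end{thm}

The module need not be abelian or uniformizable. The theorem covers the periods and logarithms of Drinfeld modules and, through \cite{AT}, Carlitz polylogarithms.

Our next result is the analogue of the estimate predicted by Baker. The degree $N$ plays the role of $\log B$. For a finite set $S$ of places we put $\deg S=\sum_{w\in S}\deg w$.

\begin{thm}\label{adelic}
Let $\phi_t=\theta+A_1\tau+\dots+A_r\tau^r$ be a Drinfeld module over $K$. Let $\alpha_1,\dots,\alpha_n\in K$, let $b_1,\dots,b_n\in\F_q[t]$ have degree at most $N$, where $N\geq1$, and assume that
$$y=\phi_{b_1}(\alpha_1)+\dots+\phi_{b_n}(\alpha_n)\neq0.$$
Put $H=h(\theta,A_1,\dots,A_r,\alpha_1,\dots,\alpha_n)+\Delta_K$. Then for every finite set $S$ of places of $K$,
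$$\sum_{w\in S}\log|y|_w\geq-CN(H+\deg S),$$
where $C$ is effective and depends only on $q,r,\iota$. In particular it does not depend on $n$.
\end{thm}

Equivalently,
$$\sum_w\max(0,\ord_w(y)-CN)\deg w\leq CNH.$$
Baker's classical formulation discards one power of each prime, while ours discards $CN$ powers. The order $NH$ is best possible for a constant independent of $n$ (Proposition \ref{sharp}).

In their work on Siegel's theorem for Drinfeld modules, D.~Ghioca and T.~Tucker assumed a lower bound at finite places that is polynomial in $N$ \cite[Statement 3.2]{GT}. They reported that Bosser expected his method to give it. Theorem \ref{adelic} with $S=\{w\}$ proves that statement, with exponent one.

Let us describe the method. As in \cite{Pap,Est}, we interpolate logarithms by functions that satisfy a Frobenius equation. We then use no auxiliary function and no algebraic independence criterion. After $m$ iterations of the equation, a linear form in the values becomes the value at $t=\theta$ of a function whose coefficients are $Q$-th powers, where $Q=q^m$. A polynomial of this kind of degree less than $Q$ is determined by its value at $\theta$, because $1,\theta,\dots,\theta^{Q-1}$ are independent over the $Q$-th powers. Our functions are very close to rational functions of logarithmic degree, and a suitable multiple of the linear form keeps the total degree below $Q$. A small value thus produces a small function, which the Frobenius equation forbids. The points contribute only $QH$ to the estimate, and $Q$ has logarithmic size. The resulting criterion, Theorem \ref{criterion}, is proved in the appendix.

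Several ingredients come from earlier work. The interpolation functions are a form of Anderson's generating functions, as in \cite{Pap,EP}, and the use of their hyperderivatives follows \cite{Mau}. Expanding over $Q$-th powers is the basic operation of the automata method \cite[Chapter 11]{Tha}, and differentiating with respect to $\theta$ to prove transcendence results goes back to Denis \cite{Den95}. Exact linear relations between points were studied through Frobenius equations and Riemann--Roch spaces by Y.-T.~Chen \cite{ChenL}. Lemma \ref{zero} is an elementary relative of the multiplicity estimates of Mahler's method \cite{Nis}.

\section{Lower bounds for logarithms}

\begin{notations}\leavevmode
\begin{itemize}
\item $\mathfrak D$ is the different of $K/\F_q(\theta^{1/\iota})$, and $d_w=(1+\ord_w\mathfrak D)\deg w$. Thus $\sum_{w\in S}d_w\leq\deg S+\Delta_K$.
\item $K_w$ is the completion of $K$ at $w$, and $\C_w$ is its completed algebraic closure. The place $w$ is infinite if $|\theta|_w>1$, and finite otherwise.
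\item The norm of a vector or matrix is the largest norm of an entry. We drop the subscript $w$ when the place is fixed.
\item For a function $f$ of $t$, the twist $f^{(i)}$ is obtained by raising its coefficients to the power $q^i$. Its hyperderivatives are defined by $f(t+T)=\sum_lf^{[l]}(t)T^l$.
\end{itemize}
\end{notations}

For a nonzero $c\in K[t]$, the product formula gives $\sum_w\log\|c\|_w\geq0$. Hence
\begin{equation}\label{liouville}
\sum_w\big|\log\|c\|_w\big|\leq2h(c).
\end{equation}

\subsection{Preliminary constructions}

We first define a ring of functions that works in the same way at finite and infinite places. Fix $w$. Let $\varpi=1/t$ if $w$ is infinite. Otherwise let $\varpi\in\F_q[t]$ be the monic irreducible polynomial with $|\varpi(\theta)|<1$. Put $\kappa=|\varpi(\theta)|^{-1}$. The ramification index of $w$ over $k$ is at most $\iota(1+\ord_w\mathfrak D)$, so
\begin{equation}\label{kappa}
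\log\kappa\leq\iota d_w.
\end{equation}

Let $\mathcal O\subset\F_q(t)$ be the valuation ring at the zero of $\varpi$. Choose an $\F_q$-basis $(e_j)$ of $\F_q(t)$ that contains a basis of $\varpi^{-i}\mathcal O$ for every $i\geq0$. For a complete field $L$ with $K_w\subset L\subset\C_w$, let $\A_L$ be the space of series $f=\sum_jc_je_j$ with $c_j\in L$ and $|c_j|\max(1,|e_j(\theta)|)\to0$. We call the $c_j$ the coefficients of $f$, and we put
$$\|f\|=\max_j|c_j|,\qquad\|f\|_*=\max_j|c_j|\max(1,|e_j(\theta)|).$$
Thus $\|f\|\leq\|f\|_*$, and $\A_L$ is the completion of $L\otimes_{\F_q}\F_q(t)$ for $\|\cdot\|_*$.

\begin{lm}\label{ring}\leavevmode
\begin{enumerate}
\item $\A_L$ is an $L$-algebra containing $L[t]$ and $\F_q(t)$. The norm $\|\cdot\|_*$ is submultiplicative. The norm $\|\cdot\|$ is multiplicative and extends the Gauss norm.
\item Evaluation at $\theta$, twisting and the hyperderivatives extend to $\A_L$, and
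$$|f(\theta)|\leq\|f\|_*,\quad\|f^{(1)}\|=\|f\|^q,\quad\|f^{(1)}\|_*\leq\|f\|_*^q,\quad\|f^{[l]}\|_*\leq\kappa^l\|f\|_*.$$
\item For $i\geq1$, the element $t-\theta^{q^i}$ is invertible in $\A_L$, and $\|(t-\theta^{q^i})^{-1}\|_*\leq\kappa$.
\end{enumerate}
\end{lm}

\begin{proof}
It suffices to check (1) and (2) on $L\otimes\F_q(t)$. Polynomials over $\F_q$ that are independent over $\F_q$ remain independent over the residue field of $L$. After clearing denominators, this shows that $\|\cdot\|$ is the Gauss norm. The other assertions follow from the definitions and from the inclusions $\varpi^{-i}\mathcal O\cdot\varpi^{-j}\mathcal O\subset\varpi^{-i-j}\mathcal O$ and $(\varpi^{-i}\mathcal O)^{[l]}\subset\varpi^{-i-l}\mathcal O$.

If $w$ is infinite, the inverse in (3) is $-\sum_{j\geq0}t^j\theta^{-(j+1)q^i}$. If $w$ is finite, $t-\theta^{q^i}$ divides $\varpi(t)-\varpi(\theta)^{q^i}$, and the quotient has integral coefficients. The latter polynomial has the inverse $\sum_{j\geq0}\varpi(\theta)^{jq^i}\varpi(t)^{-j-1}$, of norm $\kappa$.
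\end{proof}

\begin{defn}
A \emph{Frobenius system} of size $\nu$ is a pair $\delta\in K[t]$, $\Phi\in\Mat_\nu(K[t])$ with $\delta^{(j)}(\theta)\neq0$ for all $j\geq0$. We put
$$H_\Phi=h(\theta,\delta,\Phi)+\Delta_K,\qquad\delta_m=\delta\delta^{(1)}\cdots\delta^{(m-1)},\qquad\Phi_m=\Phi\Phi^{(1)}\cdots\Phi^{(m-1)}.$$
A \emph{solution at $w$} is a column $\psi\in\A_L^\nu$, with $L/K_w$ finite and separable, such that
$$\delta\psi=\Phi\psi^{(1)}.$$
It then satisfies $\delta_m\psi=\Phi_m\psi^{(m)}$. We write $K_w(\psi)$ for the field generated over $K_w$ by the coefficients of $\psi$.

An \emph{approximant of degree at most $J$} to $\psi$ is a column $\widetilde\psi\in\A_{K_w(\psi)}^\nu$ for which there is a nonzero $u\in K_w(\psi)[t]$ such that $u$ and the entries of $u\widetilde\psi$ are polynomials of degree at most $J$.
\end{defn}

The following criterion is the source of all our results. Its proof, given in the appendix, uses only what precedes.

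\begin{thm}\label{criterion}
Let $(\delta,\Phi)$ be a Frobenius system of size $\nu$, and let $\beta\in K^\nu$ be a row. Let $Q=q^m$ and $J=\lfloor Q/(2\nu\iota)\rfloor$, and assume that $\delta_m$ and $\Phi_m$ have degree at most $J$. For each $w$ in a finite set $S$ of places, let $\psi_w$ be a solution at $w$ with $\beta\psi_w(\theta)\neq0$, let $\widetilde\psi_w$ be an approximant of degree at most $J$, and put
$$\eta_w=\max\big\{|\beta\psi_w(\theta)|_w^{1/Q},\ \|\psi_w-\widetilde\psi_w\|_*\big\}.$$
Then
$$\sum_{w\in S}\log\frac1{\eta_w}\leq C\Big(H_\Phi+\deg S+\frac{h(\beta)}Q\Big),$$
where $C$ is effective and depends only on $q$ and $\nu$.
\end{thm}

\subsection{Construction of the interpolation functions}\label{construction}

Let $\phi$ be as in \eqref{tmodule}, and put $\N=A_0-\theta$. There is a unique series $\Exp=\sum_j\mathsf E_j\tau^j$ over $K$ with $\mathsf E_0=1$ and $\Exp\circ A_0=\phi_t\circ\Exp$, and it is entire at every infinite place \cite{And}. Let $\Log=\sum_j\mathsf L_j\tau^j$ be its formal inverse.

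We compute in $\Mat_n(K(t))[\![\tau]\!]$, where $\tau f=f^{(1)}\tau$. For $1\leq i\leq r$ put
$$U_i=A_i(t-A_0^{(i)})^{-1}=A_i\sum_{l<n}\frac{(\N^{(i)})^l}{(t-\theta^{q^i})^{l+1}},$$
and define
$$\U=\sum_{i=1}^rU_i\tau^i,\qquad(1-\U)^{-1}=\sum_{j\geq0}W_j\tau^j.$$
We have two factorizations
\begin{equation}\label{factor}
t-\phi_t=(1-\U)(t-A_0)=\Exp\circ(t-A_0)\circ\Log.
\end{equation}
Inverting them and comparing coefficients gives
\begin{equation}\label{Wj}
W_j=\mathsf L_j+(t-A_0)\sum_{i=1}^j\mathsf E_i(t-A_0^{(i)})^{-1}\mathsf L_{j-i}^{(i)}.
\end{equation}
In particular, if $\pi_j=\prod_{i=1}^j(t-\theta^{q^i})^n$, then $\pi_jW_j$ is a polynomial of degree at most $nj$. By Lemma \ref{ring}, the entries of $U_i$ and $W_j$ lie in $\A_{K_w}$.

For $G\in\A_L^n$ put
$$\ev(G)=\sum_{l<n}\N^lG^{[l]}(\theta).$$
This map is continuous and fixes the constant vectors. The sum defining $\ev((t-A_0)G)$ telescopes to zero, because $\N^n=0$. Since $A_0$ commutes with $\N$, we get
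\begin{equation}\label{ev}
\ev((t-A_0)G)=0,\qquad\ev(aG)=a(A_0)\ev(G)\quad(a\in\F_q[t]).
\end{equation}
Finally, consider the ball
$$\D_w=\{z\in\C_w^n:\ (q|z|)^{q^i-1}\|U_i\|_*\leq1\text{ for }1\leq i\leq r\}.$$

\begin{prop}\label{Gz}
Let $z\in\D_w\cap L^n$. Then
$$\|W_jz^{(j)}\|_*\leq|z|\,q^{1-q^j}\qquad(j\geq0).$$
The series $G_z=\sum_jW_jz^{(j)}$ converges in $\A_L^n$, the series $\Log z$ converges, and
$$(1-\U)G_z=z,\qquad\ev(G_z)=\Log z.$$
\end{prop}

\begin{proof}
We may assume that $z\neq0$. Put $\rho=q|z|$, so that $\|U_i\|_*\leq\rho^{1-q^i}$. We have $W_0=1$ and $W_j=\sum_{1\leq i\leq\min(j,r)}U_iW_{j-i}^{(i)}$ for $j\geq1$. By induction $\|W_j\|_*\leq\rho^{1-q^j}$, which gives the estimate. The same recursion gives $(1-\U)G_z=z$. By \eqref{Wj} and \eqref{ev} we have $\ev(W_jz^{(j)})=\mathsf L_jz^{(j)}$, and we conclude by continuity.
\end{proof}

\begin{defn}\label{depth}
A vector $\lambda\in\C_w^n$ is a \emph{$w$-adic logarithm of depth at most $s$} of $\alpha\in K^n$ if one of the following holds:
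\begin{itemize}
\item[(a)] there is a nonzero $a\in\F_q[t]$ of degree at most $s$ such that $z=\phi_a(\alpha)$ lies in $\D_w$ and $a(A_0)\lambda=\Log z$;
\item[(b)] $w$ is infinite, $\Exp\lambda=\alpha$, and $\lambda=A_0^j\Log z$ for some $z\in\D_w$ and $0\leq j\leq s$.
\end{itemize}
\end{defn}

\begin{remarque}
At an infinite place, $\Exp$ and $\Log$ are mutually inverse near $0$, and $|A_0^{-j}|=O(|\theta|^{-j})$. Every $\lambda$ with $\Exp\lambda\in K^n$ therefore has depth at most $\log\max(1,|\lambda|)+O(1)$, the constant depending on $\phi$ and $w$.

Suppose next that $w$ is finite, of ramification index $e$ over $k$, and that $\alpha$ and the $A_i$ are integral at $w$. Then $\|U_i\|_*\leq\kappa^n$, so $\D_w$ contains all vectors of order at least $ne+1$. In (a) we may take for $a$ the characteristic polynomial of $\phi_t$ on the $\F_q$-space of integral vectors modulo that order. The depth is thus at most $n(ne+1)\deg w$. In this case the bound of Theorem \ref{main} is polynomial in $\deg w$, and does not involve the cardinality of the residue field.
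\end{remarque}

\subsection{Functional equation}

Until the end of Section \ref{mainresult} we keep the hypotheses of Theorem \ref{main}. The letters $C,C_1,C_2$ denote effective constants depending only on $q,n,r,d,\iota$, and $C$ may change from line to line.

For $a\in\F_q[t]$ and $x\in\C_w^n$, substitute $T=\phi_t$ in the polynomial $(a(t)-a(T))/(t-T)$ and apply the result to $x$. This gives a vector $\Gamma_{a,x}\in\C_w[t]^n$ with
\begin{equation}\label{Gamma}
(t-\phi_t)\Gamma_{a,x}=a(t)x-\phi_a(x),\qquad\deg\Gamma_{a,x}<\deg a.
\end{equation}
Its coefficients are $\F_q$-linear combinations of the $\phi_{t^j}(x)$ with $j<\deg a$.

\begin{prop}\label{G}
The field $L=K_w(\lambda)$ is finite and separable over $K_w$. There is $G\in\A_L^n$ such that
\begin{equation}\label{functional}
G=\alpha+\sum_{i=1}^rU_iG^{(i)},\qquad\ev(G)=\lambda,\qquad\log\|G\|_*\leq q^{C(s+1)}H.
\end{equation}
For every $M\geq1$ there is $G_M\in\A_L^n$, a quotient of a polynomial vector by a polynomial, both over $L$ and of degree at most $s+nM$, such that
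$$\log\|G-G_M\|_*\leq q^{C(s+1)}H-q^M.$$
\end{prop}

\begin{proof}
In case (a) of Definition \ref{depth} put $b=1$. Here $L=K_w$.

In case (b) put $a=1$ and $b=t^j$. As $\Exp$ is entire, the double series $\Exp(\Log z)$ may be rearranged, and it equals $z$. So $z=\Exp(A_0^{-j}\lambda)$ and $\phi_b(z)=\alpha$. The map $\phi_b$ has invertible Jacobian $A_0^j$, so $z$ is separable algebraic over $K$. The formulas expressing $\lambda$ and $z$ in terms of each other show that $L=K_w(z)$.

In both cases we have $z\in L^n$ and
$$\phi_a(\alpha)=\phi_b(z),\qquad a(A_0)\lambda=b(A_0)\Log z.$$
Put $\Gamma=\Gamma_{a,\alpha}-\Gamma_{b,z}$ and
$$G=a^{-1}\big(bG_z+(t-A_0)\Gamma\big).$$
By \eqref{factor} and \eqref{Gamma} we have $(1-\U)G=a^{-1}(bz+a\alpha-bz)=\alpha$. By \eqref{ev} we have $\ev(G)=\lambda$. Define $G_M$ by the same formula, with $G_z$ replaced by $\sum_{j<M}W_jz^{(j)}$. Then $a\pi_{M-1}$ and $a\pi_{M-1}G_M$ are polynomials of degree at most $s+nM$.

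It remains to estimate the norms. By \eqref{liouville},
$$\|U_r\|_*\geq\|A_r\|/\|t-A_0^{(r)}\|\geq q^{-CH},$$
so $z\in\D_w$ implies $\log|z|\leq CH$. For any $x$ we have $\max(1,|\phi_t(x)|)\leq q^H\max(1,|x|)^{q^r}$. Hence $\log\|\Gamma\|\leq Cq^{rs}H$. Moreover $\|t\|_*\leq\kappa$ and $\|a^{-1}\|_*\leq\kappa^s$, with $\log\kappa\leq\iota H$ by \eqref{kappa}. Both estimates now follow from Proposition \ref{Gz}.
\end{proof}

\subsection{Frobenius system}

\begin{prop}\label{system}
Let $\nu=(1+n^2r)^d$. There are a Frobenius system $(\delta,\Phi)$ of size $\nu$ and degree at most $2nrd$, a solution $\psi$ at $w$, and a row $\beta\in K^\nu$ such that
$$P(\lambda)=\beta\psi(\theta),\qquad H_\Phi\leq CH,\qquad h(\beta)\leq h(P)+CH.$$
For every $M\geq1$ there is an approximant $\psi_M$ of degree at most $C_1(s+M)$ with
$$\log\|\psi-\psi_M\|_*\leq q^{C_1(s+1)}H-q^M.$$
\end{prop}

\begin{proof}
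Let $\chi$ be the column formed by $1$ and the entries of the vectors $(G^{[l]})^{(i)}$, for $0\leq l<n$ and $0\leq i<r$. Twisting commutes with hyperderivatives, so \eqref{functional} gives
$$G^{[l]}=\alpha^{[l]}+\sum_{i=1}^r\sum_{l'=0}^lU_i^{[l-l']}(G^{[l']})^{(i)}.$$
For $1\leq i\leq r$, the entries of $(G^{[l']})^{(i)}$ occur in $\chi^{(1)}$. For $l<n$, the matrix $U_i^{[l]}$ vanishes at infinity, and its only possible pole is at $\theta^{q^i}$ and has order less than $2n$. Therefore
$$\pi_r^2\,\chi=\Theta\chi^{(1)}$$
for a matrix $\Theta$ over $K[t]$ of degree at most $2nr$ and height at most $CH$.

Take $\delta=\pi_r^{2d}$, $\Phi=\Theta^{\otimes d}$ and $\psi=\chi^{\otimes d}$. The zeros of $\delta^{(j)}$ are the $\theta^{q^{i+j}}$ with $1\leq i\leq r$, so $\delta^{(j)}(\theta)\neq0$. The relation $\lambda=\sum_l\N^lG^{[l]}(\theta)$ expresses the coordinates of $\lambda$ as linear forms of height at most $CH$ in $\chi(\theta)$. Homogenizing $P$ by means of the entry $1$ gives $\beta$. The same relation shows that $K_w(\psi)$ contains $K_w(\lambda)=L$. Thus $K_w(\psi)=L$.

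Build $\psi_M$ from $G_M$ in the way that $\psi$ was built from $G$. This involves a bounded number of hyperderivatives, twists and products, so it multiplies the degrees of numerators and denominators by a bounded factor. The error estimate follows from Proposition \ref{G}, Lemma \ref{ring} and \eqref{kappa}.
\end{proof}

\subsection{The main result}\label{mainresult}

\begin{proof}[Proof of Theorem \ref{main}]
We use the data of Proposition \ref{system}. Given $M\geq1$, let $Q=q^m$ be the least power of $q$ such that
$$\lfloor Q/(2\nu\iota)\rfloor\geq\max\{C_1(s+M),\,2nrd\,m\}.$$
Then $Q\leq C(s+M)$. Theorem \ref{criterion}, with $S=\{w\}$ and the approximant $\psi_M$, gives
\begin{equation}\label{alternative}
\max\Big\{\frac1Q\log|P(\lambda)|,\ \log\|\psi-\psi_M\|_*\Big\}\geq-C_2\Big(H+\frac{h(P)}Q\Big),
\end{equation}
with $C_2$ independent of $M$.

Put $X=H+h(P)$, and choose the least $M\geq1$ with $q^M>q^{C_1(s+1)}H+C_2X$. Then $M\leq C(s+\log X)$ and $\log\|\psi-\psi_M\|_*<-C_2X$. So \eqref{alternative} must hold for the first term of the maximum, and we obtain
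$$-\log|P(\lambda)|\leq C_2\big(h(P)+QH\big)\leq C\big(h(P)+H(s+\log X)\big).$$
Finally $H\log X=H\log H+H\log(1+h(P)/H)\leq H\log H+2h(P)$.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Theorem \ref{carlitz}]
Take $\phi_t=\theta+\tau$ acting on $n$ coordinates, and let $w$ be the place defined by $K\subset\C_\infty$. Then $|\cdot|_w$ is a power, with exponent at least $1$, of the absolute value of $\C_\infty$. We have $\|U_1\|_*=|\theta|_w^{-q}\leq q^{-q}$, so $\D_w$ contains the closed unit ball. On that ball the Carlitz exponential and logarithm are mutually inverse isometries. For $s=\lceil\log H\rceil$, the vector $\theta^{-s}(\lambda_1,\dots,\lambda_n)$ lies in the unit ball. So $(\lambda_1,\dots,\lambda_n)$ has depth at most $s$. Now apply Theorem \ref{main}, noting that $h(\theta)$, $\Delta_K$, $\deg w$ and $\iota$ are bounded in terms of $K$.
\end{proof}

For Theorem \ref{adelic} we interpolate the whole linear form by a single function. The size of the system is then independent of the number of points.

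\begin{proof}[Proof of Theorem \ref{adelic}]
We use Section \ref{construction} in dimension one, so that $U_i=A_i/(t-\theta^{q^i})$. Constants now depend only on $q,r,\iota$.

If $y\notin\D_w$, then $(q|y|_w)^{q^i-1}\kappa|A_i|_w>1$ for some $i$. By \eqref{kappa} this gives
$$\log|y|_w\geq-1-\iota d_w-h_w(A_1,\dots,A_r).$$
Such places of $S$ contribute at least $-C(H+\deg S)$ in total. We may therefore assume that $y\in\D_w$ and $|y|_w<1$ for all $w\in S$.

Put $c=\sum_ib_i(t)\alpha_i$ and $\Gamma=\sum_i\Gamma_{b_i,\alpha_i}$. These lie in $K[t]$, and $(t-\phi_t)\Gamma=c-y$ by \eqref{Gamma}. The $b_i$ have coefficients in $\F_q$, so $h(c)\leq H$. For $w\in S$ define
$$G=G_y+(t-\theta)\Gamma\in\A_{K_w}.$$
By \eqref{factor} we have $G=c+\sum_iU_iG^{(i)}$. Hence $\psi_w=(1,G,G^{(1)},\dots,G^{(r-1)})^T$ is a solution of the system
$$\delta=\prod_{i=1}^r(t-\theta^{q^i}),\qquad
\Phi=\delta\begin{pmatrix}
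1&0&\cdots&0&0\\
c&U_1&\cdots&U_{r-1}&U_r\\
0&1&&&0\\
\vdots&&\ddots&&\vdots\\
0&&&1&0
\end{pmatrix}.$$
This system does not depend on $w$, and $H_\Phi\leq CH$. The matrix $\Phi$ is block triangular. Its two diagonal blocks have degree at most $r$, and the remaining block has degree at most $r+N$. Thus $\delta_m$ and $\Phi_m$ have degree at most $rm+N$. The least $Q=q^m$ with $Q\geq2(r+1)\iota(rm+N)$ satisfies $Q\leq CN$.

Let $\widetilde\psi_w$ be obtained from $\psi_w$ by replacing $G$ with $(t-\theta)\Gamma$. It is a polynomial vector of degree at most $N$. By Proposition \ref{Gz} we have $\|G_y-y\|_*<|y|_w$. It follows that
$$|G(\theta)|_w=|y|_w\neq0,\qquad\|\psi_w-\widetilde\psi_w\|_*\leq|y|_w.$$
Theorem \ref{criterion} applies with $\beta=(0,1,0,\dots,0)$ and $\eta_w=|y|_w^{1/Q}$. It gives $\sum_{w\in S}\log|y|_w\geq-CQ(H+\deg S)$, as required.
\end{proof}

\begin{prop}\label{sharp}
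Take the Carlitz module over $k$, the place $w$ at which $\theta$ vanishes, and $\alpha_i=\theta^{qi+1}$ for $1\leq i\leq n$, so that $H=qn+1$ in Theorem \ref{adelic}. For every $N\geq1$ there are $b_i$ of degree at most $N$ such that $y\neq0$ and $\log|y|_w\leq-NH/(q+1)$.
\end{prop}

\begin{proof}
If $b_i\neq0$, then $\phi_{b_i}(\alpha_i)$ is a polynomial in $\theta$ of degree $(qi+1)q^{\deg b_i}$. These degrees are distinct for distinct $i$. So the $\F_q$-linear map $(b_i)\mapsto y$ is injective. Its source has dimension $n(N+1)$, so some nonzero $y$ is divisible by $\theta^{nN}$.
\end{proof}

\section{Appendix: Proof of Theorem \ref{criterion}}

We first reduce to $\iota=1$. Replace $\theta$ by $\theta^{1/\iota}$, and substitute $t^\iota$ for $t$ in all the data. This commutes with twisting, multiplies degrees by $\iota$, preserves the values and $\Delta_K$, and does not increase heights. The elements $e_j(t^\iota)$ can be completed to a basis of the kind used to define $\A_L$ for $\theta^{1/\iota}$. Hence both norms and the fields $K_w(\psi_w)$ are preserved.

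From now on $K/k$ is separable, and $C$ denotes effective constants depending only on $q$ and $\nu$. If $L$ is $K$ or a finite separable extension of $K_w$, and $Q$ is a power of $q$, then
\begin{equation}\label{pbasis}
1,\theta,\dots,\theta^{Q-1}\ \text{ is a basis of $L$ over its subfield of $Q$-th powers.}
\end{equation}

\subsection{A zero estimate}

\begin{lm}\label{zero}
Let $B\in K[t]^\nu$ be a row. There are numbers $\ell_w(B)\geq0$ with
$$\sum_w\ell_w(B)\leq C(H_\Phi+h(B))$$
such that every solution $\psi$ at $w$ satisfies $B\psi=0$ or $\big|\log\|B\psi\|\big|\leq\ell_w(B)$.
\end{lm}

\begin{proof}
Put $R=B\psi$. For $0\leq j\leq\nu$ we have
$$\delta^{(j)}\cdots\delta^{(\nu-1)}R^{(j)}=B^{(j)}\Phi^{(j)}\cdots\Phi^{(\nu-1)}\psi^{(\nu)}.$$
The $\nu+1$ rows that multiply $\psi^{(\nu)}$ are linearly dependent, and Cramer's rule gives a nontrivial relation whose nonzero coefficients are minors up to sign. We obtain $c_0,\dots,c_\nu\in K[t]$, not all zero and independent of $w$ and $\psi$, such that
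$$\sum_{j=0}^\nu c_jR^{(j)}=0,\qquad h(c_j)\leq C(H_\Phi+h(B)).$$
If $R\neq0$, two nonzero terms of this sum have the same norm. Thus $\|c_i\|\,\|R\|^{q^i}=\|c_j\|\,\|R\|^{q^j}$ for some $i\neq j$ with $c_ic_j\neq0$. We may therefore take $\ell_w(B)=\sum_{c_j\neq0}\big|\log\|c_j\|_w\big|$, and \eqref{liouville} bounds the sum over $w$.
\end{proof}

\subsection{Two preliminary lemmas}

The first lemma rescales a row so that its last $J$ coordinates in the basis \eqref{pbasis} vanish.

\begin{lm}\label{gap}
Let $\gamma\in K^\nu$ be a row, let $Q=q^m$, and let $J$ be an integer with $0\leq J\leq Q/(2\nu)$. There are $\xi\in K^\times$ and a row $B\in K[t]^\nu$ of degree less than $Q-J$ such that
$$B^{(m)}(\theta)=\xi\gamma,\qquad\max\Big\{h(B),\frac{h(\xi)}Q\Big\}\leq\frac{2h(\gamma)}Q+5\nu\big(h(\theta)+\Delta_K\big).$$
\end{lm}

\begin{proof}
Let $\mathfrak i$ be the divisor of poles of $\theta$, of degree $D=h(\theta)=[K:k]$. Let $\mathfrak c$ be the least effective divisor that bounds the poles of all entries of $\gamma$. Its degree is $h(\gamma)$. For a divisor $\mathfrak a$, let $\mathcal L(\mathfrak a)$ be its Riemann--Roch space. The theorems of Riemann and Hurwitz give $\dim_{\F_q}\mathcal L(\mathfrak a)>\deg\mathfrak a-\Delta_K$. If $\mathfrak a$ is effective, then also $\dim_{\F_q}\mathcal L(\mathfrak a)\leq\deg\mathfrak a+D$.

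Let $e$ be the least integer with $eD\geq2h(\gamma)/Q+4\nu(D+\Delta_K)$. Consider the equations
$$\xi\gamma_i-\sum_{j=0}^{Q-J-1}b_{ij}^Q\theta^j=0\qquad(1\leq i\leq\nu)$$
in the unknowns $\xi\in\mathcal L(Qe\mathfrak i-\mathfrak c)$ and $b_{ij}\in\mathcal L(e\mathfrak i)$. They are $\F_q$-linear, and their left sides lie in $\mathcal L(Q(e+1)\mathfrak i)$. The dimension of the source exceeds that of the target by more than
\begin{multline*}
QeD-h(\gamma)-\Delta_K+\nu(Q-J)(eD-\Delta_K)-\nu\big(Q(e+1)D+D\big)\\
\geq\tfrac12QeD-h(\gamma)-2\nu Q(D+\Delta_K)\geq0.
\end{multline*}
So there is a nonzero solution, and it has $\xi\neq0$ by \eqref{pbasis}. Put $B_i=\sum_jb_{ij}t^j$. Then $h(B)\leq eD$ and $h(\xi)\leq QeD$, which gives the bound.
\end{proof}

The second lemma is a metric form of \eqref{pbasis}. The field $K_w(\psi)$ may have large degree and be wildly ramified. The functional equation gives an estimate that does not involve its degree.

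\begin{lm}\label{local}
For $w\in S$, let $\psi_w$ be a solution at $w$. There are numbers $\ell'_w\geq0$ with $\sum_{w\in S}\ell'_w\leq C(H_\Phi+\deg S)$ such that
$$\|F\|\leq q^{\ell'_w}\,|F^{(m)}(\theta)|^{1/Q}$$
for every $Q=q^m$ and every $F\in K_w(\psi_w)[t]$ of degree less than $Q$.
\end{lm}

\begin{proof}
Fix $w$, and write $\psi=\psi_w$ and $L=K_w(\psi)$. By \eqref{pbasis}, there is a unique ring homomorphism
$$\T:L\longrightarrow L[\![X]\!],\qquad\T(x)=\sum_{j\geq0}\partial_j(x)X^j,$$
with $\partial_0(x)=x$ and $\T(\theta)=\theta+X$. Indeed, modulo $X^Q$ it must be given by
\begin{equation}\label{taylor}
\T\Big(\sum_{l<Q}x_l^Q\theta^l\Big)\equiv\sum_{l<Q}x_l^Q(\theta+X)^l,
\end{equation}
and these formulas define compatible homomorphisms. For $Q>j$ the map $\partial_j$ is linear over the complete field of $Q$-th powers, so it is bounded and $\F_q$-linear. We shall find $\rho\leq1$, not too small, such that
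\begin{equation}\label{cauchy}
|\partial_j(x)|\rho^j\leq|x|\qquad(x\in L,\ j\geq0).
\end{equation}

\emph{Step 1: the field $K_w$.} Write the elements $x\in K_w$ as Laurent series in a uniformizer $\pi$, and expand $x(\pi(1+Y))=\sum_jx_jY^j$. Then $|x_j|\leq|x|$. For $x=\theta$ we have $\theta_1=\pi\,d\theta/d\pi$. Since $\ord_w(d\theta)\leq\ord_w\mathfrak D$, we get $|\theta_1|\geq q^{-d_w}$. By uniqueness, $\T(x)$ is obtained from $\sum_jx_jY^j$ by solving $X=\sum_{j\geq1}\theta_jY^j$ for $Y$. With $Y=(\theta_1/\theta)Y'$ and $X=(\theta_1^2/\theta)X'$, this equation reads
$$X'=Y'+\sum_{j\geq2}\frac{\theta_j}{\theta}\Big(\frac{\theta_1}{\theta}\Big)^{j-2}Y'^j.$$
Its coefficients are integral. So $Y'$, and hence $Y$, is a power series in $X'$ with integral coefficients. It follows that
\begin{equation}\label{cauchy0}
|\partial_j(x)|\rho_0^j\leq|x|\quad(x\in K_w),\qquad\text{where }\rho_0=q^{-2d_w-h_w(\theta)}.
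\end{equation}

\emph{Step 2: the coefficients of $\psi$.} Let the $\partial_j$ act on the coefficients of elements of $\A_L$. They still satisfy Leibniz's rule, and $\partial_j\psi^{(m)}=0$ for $0<j<q^m$. For $j<q^m$, the equation $\delta_m\psi=\Phi_m\psi^{(m)}$ therefore gives
$$\delta_m\,\partial_j\psi=(\partial_j\Phi_m)\psi^{(m)}-\sum_{i<j}(\partial_{j-i}\delta_m)\,\partial_i\psi.$$
Put $\mu=\max(1,\|\Phi\|/\|\delta\|)\max(1,\|\psi\|)$. By \eqref{cauchy0} and induction on $j$,
$$\|\partial_j\psi\|\rho_0^j\leq\frac{\|\Phi_m\|}{\|\delta_m\|}\|\psi\|^{q^m}\leq\mu^{q^m}\qquad(j<q^m).$$
For $j\geq1$ we may choose $m$ with $j<q^m\leq qj$. With $\rho=\rho_0/(q\mu^q)$, we obtain $\|\partial_j\psi\|\rho^j\leq q^{-j}$.

\emph{Step 3: the field $L$.} The $x\in L$ with $|\partial_j(x)|\rho^j\to0$ form a $K_w$-subalgebra, hence a subfield. It contains the coefficients of $\psi$, so it is all of $L$. The Gauss norm of radius $\rho$ on power series is multiplicative. Therefore $x\mapsto\max_j|\partial_j(x)|\rho^j$ is an absolute value on $L$. By \eqref{cauchy0} it extends that of $K_w$. As $K_w$ is complete, it is the given absolute value. This proves \eqref{cauchy}.

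\emph{Step 4: conclusion.} Let $\deg F<Q=q^m$ and $x=F^{(m)}(\theta)$. By \eqref{taylor},
$$F^{(m)}(t)=\sum_{j<Q}\partial_j(x)(t-\theta)^j.$$
Hence $\|F\|^Q\leq|x|\,(q^{h_w(\theta)}/\rho)^Q$, and we may take
$$\ell'_w=2h_w(\theta)+2d_w+1+q\log\mu.$$
Finally $\log\mu\leq h_w(\Phi)+\big|\log\|\delta\|_w\big|+\log\max(1,\|\psi_w\|)$. The sum of the right side over $w\in S$ is at most $CH_\Phi$, by \eqref{liouville} and by Lemma \ref{zero} applied to the $\nu$ coordinate rows.
\end{proof}

\subsection{Proof of the theorem}

Put $\gamma=\beta\Phi_m(\theta)$. Since $\Phi_m$ and $\delta_m$ have degree at most $Q$ and height at most $QH_\Phi$, we have
$$h(\gamma)\leq h(\beta)+2QH_\Phi,\qquad h(\delta_m(\theta))\leq2QH_\Phi.$$
Take $\xi$ and $B$ from Lemma \ref{gap}, and put $\zeta=\xi\delta_m(\theta)\neq0$. These do not depend on $w$, and
\begin{equation}\label{heightB}
h(B)+\frac{h(\zeta)}Q\leq C\Big(H_\Phi+\frac{h(\beta)}Q\Big).
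\end{equation}

Fix $w\in S$ and put $R=B\psi_w$. Then
$$R^{(m)}(\theta)=\xi\beta\Phi_m(\theta)\psi_w^{(m)}(\theta)=\zeta\,\beta\psi_w(\theta)\neq0.$$
So $R\neq0$, and Lemma \ref{zero} gives
\begin{equation}\label{lower}
\|R\|\geq q^{-\ell_w(B)}.
\end{equation}

We now bound $\|R\|$ from above. Let $u$ be a denominator of $\widetilde\psi_w$ as in the definition of an approximant, and put $\epsilon=\widetilde\psi_w-\psi_w$. Then
$$F=B(u\widetilde\psi_w)=uR+uB\epsilon$$
is a polynomial over $K_w(\psi_w)$ of degree less than $(Q-J)+J=Q$. We have
$$F^{(m)}(\theta)=u^{(m)}(\theta)\,\zeta\,\beta\psi_w(\theta)+(uB)^{(m)}(\theta)\,\epsilon^{(m)}(\theta).$$
The polynomials $u$ and $uB$ also have degree less than $Q$, and any such polynomial $f$ satisfies $|f^{(m)}(\theta)|^{1/Q}\leq q^{h_w(\theta)}\|f\|$. Moreover $|\beta\psi_w(\theta)|\leq\eta_w^Q$, and $|\epsilon^{(m)}(\theta)|\leq\|\epsilon\|_*^Q\leq\eta_w^Q$ by Lemma \ref{ring}. Hence
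$$|F^{(m)}(\theta)|^{1/Q}\leq q^{\ell''_w}\|u\|\,\eta_w,\qquad\text{where }\ell''_w=h_w(\theta)+h_w(B)+\frac{h_w(\zeta)}Q.$$
Lemma \ref{local} gives $\|F\|\leq q^{\ell'_w+\ell''_w}\|u\|\eta_w$. As the norm $\|\cdot\|$ is multiplicative, we deduce
\begin{equation}\label{upper}
\|R\|\leq\max\Big\{\frac{\|F\|}{\|u\|},\ \|B\|\,\|\epsilon\|\Big\}\leq q^{\ell'_w+\ell''_w}\eta_w.
\end{equation}

Comparing \eqref{lower} and \eqref{upper}, we find
$$\log\frac1{\eta_w}\leq\ell_w(B)+\ell'_w+\ell''_w.$$
By Lemma \ref{zero}, Lemma \ref{local} and \eqref{heightB}, the sum of the right side over $w\in S$ is at most $C(H_\Phi+\deg S+h(\beta)/Q)$. This proves Theorem \ref{criterion}.\qed

\end{document}
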